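# The diameter-free Vinogradov mean value theorem in all degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the main conjecture in Vinogradov's mean value theorem for every finite set $X$ in a field of characteristic zero, with a loss $|X|^\varepsilon$ and no dependence on the diameter or spacing of $X$. This settles a conjecture of Mudgal and Wooley, previously known only in degree two. It follows from a decoupling inequality for nondegenerate curves whose constant depends on the number of arcs and not on their length. As an application, $|(A-A)^{(2k^2+1)}|\gg_k|A|^k$ for every finite $A\subset\mathbb C$.

## 1. Introduction

For a finite set $X$ in a field, let $J_{s,n}(X)$ count the solutions in $X^{2s}$ of
$$x_1^j+\dots+x_s^j=x_{s+1}^j+\dots+x_{2s}^j\qquad(1\le j\le n).$$
For $X\subset\mathbb Z$ with $|X|\ge2$, the theorems of Bourgain, Demeter and Guth [4] and of Wooley [14] give
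$$J_{s,n}(X)\ll(\operatorname{diam}X)^{\varepsilon}\big(|X|^s+|X|^{2s-n(n+1)/2}\big).$$
This says nothing about very sparse sets. The *diameter-free conjecture*, stated by Mudgal and by Wooley (see [15] and [6, §1.1]), asserts that $\operatorname{diam}X$ can be replaced by $|X|$.

For $n=2$, Bourgain and Demeter [3] and Mudgal [12] obtained partial results. Cushman, Demeter and Wu [6] recently settled this case for all $X\subset\mathbb R$. For $n\ge3$, Biggs [2] treated special sets defined by digit restrictions, but to my knowledge the conjecture was open in every such degree. We prove it.

**Theorem 1.** Let $s,n\ge1$ and $\varepsilon>0$. Every finite subset $X$ of a field of characteristic zero satisfies
$$J_{s,n}(X)\ll_{s,n,\varepsilon}|X|^{s+\varepsilon}+|X|^{2s-n(n+1)/2+\varepsilon}.$$

The set $\{1,\dots,N\}$ shows that this is sharp apart from $\varepsilon$.

### The decoupling theorem

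Let $\mathbb K$ be $\mathbb R$ or $\mathbb C$. A *cube* $I\subset\mathbb K$ is a closed interval or a closed axis-parallel square. Write $\delta_I$ for its side length and $c_I$ for its lower left corner. Let $Q_0$ be the unit cube with corner $0$.

Let $M\ge2$. An *$M$-curve* on a cube $Q$ of side at most $1$ is a map $\gamma:Q\to\mathbb K^n$, of class $C^{n+1}$ if $\mathbb K=\mathbb R$ and holomorphic near $Q$ if $\mathbb K=\mathbb C$, such that on $Q$
$$|\gamma^{(j)}|\le M\quad(1\le j\le n+1),\qquad|\det(\gamma',\dots,\gamma^{(n)})|\ge1/M.$$
For a cube $I\subset Q$, let $A_I$ be the matrix with columns $\delta_I^j\gamma^{(j)}(c_I)$, $1\le j\le n$. Define the box
$$\theta_I(M)=\gamma(c_I)+\{A_Iv:|v|\le M\}.$$
We regard $\mathbb K^n$ as a real Euclidean space. The *spectrum* of a function is the support of its Fourier transform.

**Theorem 2.** Let $p=n(n+1)$ and $\varepsilon>0$. There is a constant $C_{n,\varepsilon}$ with the following property. Let $\gamma$ be an $M$-curve on $Q_0$, and let $\mathcal X$ be a set of $N$ dyadic subcubes of equal size. If $f_\omega\in L^p(\mathbb K^n)$ has spectrum in $\theta_\omega(M)$ for each $\omega\in\mathcal X$, then
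$$\Big\|\sum_{\omega\in\mathcal X}f_\omega\Big\|_p\le M^{C_{n,\varepsilon}}N^\varepsilon\Big(\sum_{\omega\in\mathcal X}\|f_\omega\|_p^2\Big)^{1/2}.\tag{1}$$

The theorem of [4] has $\delta_\omega^{-\varepsilon}$ in place of $N^\varepsilon$.

### Applications to growth

Let $E_s(\gamma;X)$ count the solutions in $X^{2s}$ of $\sum_{i\le s}\gamma(x_i)=\sum_{i>s}\gamma(x_i)$.

**Theorem 3.** Let $n\ge2$. Let $P_1,\dots,P_n,Q$ be complex polynomials of degree at most $d$, with the $P_j$ linearly independent. Let $U\subset\mathbb C$ be a convex open set on which $Q$ has no zero, and suppose $\gamma'=(P_1,\dots,P_n)/Q$ on $U$. Then every finite $X\subset U$ satisfies
$$E_s(\gamma;X)\ll_{s,n,d,\varepsilon}|X|^{s+\varepsilon}+|X|^{2s-n(n+1)/2+\varepsilon}.$$

Write $A^{(m)}$ for the $m$-fold product set of $A$.

**Corollary 4.** Let $A\subset\mathbb C$ be finite and nonempty, and let $k,m\ge1$ and $n\ge2$ be integers.

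(a) For any distinct $b_1,\dots,b_n\in\mathbb C$,
$$\prod_{j=1}^n|(A+b_j)^{(m)}|\gg_{m,n,\varepsilon}|A|^{\min\{m,\,n(n+1)/2\}-\varepsilon}.$$

(b) If $m=2k^2+1$, then $|(A-A)^{(m)}|\gg_k|A|^k$ and $|(A+A)^{(m)}|\gg_k|A|^k$.

(c) If $|A+A|\le K|A|$ and $m=(k+1)(2k+1)$, then $|A^{(m)}|\gg_{k,\varepsilon}|A|^{k+1-\varepsilon}K^{-2k(k+1)}$.

Balog, Roche-Newton and Zhelezov [1] conjectured that $|(A-A)^{(m)}|\gg_k|A|^k$ for real sets and some $m=m(k)$. This was proved for rational sets in [11]. For real sets, Bradshaw [5] proved it with $kA-kA$ in place of $A-A$ and $m=2^{2k-1}$.

Unbounded growth over $\mathbb C$ can also be approached through the weak polynomial Freiman–Ruzsa theorem and the subspace theorem, as in [13]. That method gives exponents at most logarithmic in $m$, and the point of (b) is the polynomial dependence. Garaev and Konyagin [7] have related recent work, which I have not been able to compare with Corollary 4.

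Part (c) corresponds to the case $f=\log$ of the higher convexity theorems of [10] and [5]. There the number of factors and the power of $K$ are both exponential in $k$. Those theorems allow arbitrary $k$-convex functions, which ours do not.

### Method

We adapt the bilinear iteration of Guo, Li, Yung and Zorin-Kranich [8], which is modelled on Wooley's efficient congruencing [14] (see also [9]). That iteration gains whenever passing to a shorter arc reduces the number of frequencies. For an arbitrary set this need not happen, and different parts of the set may split at unrelated scales.

We assume that Theorem 2 fails and study nearly extremal examples.

- Section 4 shows that their splitting can be synchronised.
- Section 5 shows that some splitting must occur between scales $\delta$ and $\delta^n$. This uses the disjointness of cones of chord directions together with interpolation, an idea from [6].
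- Section 6 shows that the splitting decays exponentially along a geometric progression of scales, however finely spaced.

The last two statements are incompatible. The proof does not use [4] or [6] as an input. It uses only Bernstein's inequality and the Mikhlin, Riesz–Thorin and Littlewood–Paley theorems.

## 2. Preliminaries

The letter $C$ denotes constants depending only on $n$, which may change from line to line. Let $\gamma$ be an $M$-curve on $Q$.

**Rescaling.** For $c\in Q$ and $0<\Delta\le1$, let $A$ have columns $\Delta^j\gamma^{(j)}(c)$, and put
$$\tilde\gamma(u)=A^{-1}\big(\gamma(c+\Delta u)-\gamma(c)\big).$$
Since $\|A^{-1}\|\le M^C\Delta^{-n}$, Taylor's theorem gives
$$\tilde\gamma(u)=(u,u^2/2!,\dots,u^n/n!)+O(M^C\Delta)\tag{2}$$
in $C^{n+1}$ on the set where $|u|\le4$ and $c+\Delta u\in Q$.

Take $c=c_I$ and $\Delta=\delta_I$. The determinant for $\tilde\gamma$ is a ratio of two values of the determinant for $\gamma$, so $\tilde\gamma$ is an $M^C$-curve on $Q_0$. The affine map $\xi\mapsto A^{-1}(\xi-\gamma(c))$ takes boxes of $\gamma$ to boxes of $\tilde\gamma$. Thus Theorem 2 on $Q_0$ implies the same statement on any cube of side at most $1$. We also obtain
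$$\gamma(I)\cup\theta_{I'}(M)\subset\theta_I(M^C)\quad(I'\subset I),\qquad\theta_I(M)+B(0,\delta_I^n)\subset\theta_I(M^C).\tag{3}$$

**Separation.** The determinant condition gives $|\gamma'|\ge M^{-C}$ and, for $n\ge2$, $|\gamma'\wedge\gamma''|\ge M^{-C}$. Hence $\gamma$ is $M^C$-bi-Lipschitz on each cube of side $M^{-C}$. For $n\ge2$ the same holds for the map $z\mapsto\mathbb K\gamma'(z)$ into projective space.

For $n=1$ the boxes therefore overlap at most $M^C$ times, and Theorem 2 follows from Plancherel's theorem.

**A weight.** Fix a function $\psi\asymp(1+|x|)^{-10n}$ on $\mathbb K^n$ with spectrum in the unit ball. To obtain one, convolve $(1+|x|)^{-10n}$ with a nonzero nonnegative Schwartz function with spectrum in that ball.

## 3. Extremal sequences

In Sections 3–7, let $n\ge2$ and assume Theorem 2 in all lower dimensions. Let $\eta$ be the infimum of those $\varepsilon>0$ for which (1) holds with some constant $C_{n,\varepsilon}$. Cauchy–Schwarz gives $\eta\le1/2$. **Suppose for a contradiction that $\eta>0$**, and put $\beta=\frac12+\eta$.

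For every large $k$ there is an example in which
$$\Big\|\sum f_\omega\Big\|_p>M^kN^{\eta-1/k}\Big(\sum\|f_\omega\|_p^2\Big)^{1/2}.$$
Cauchy–Schwarz forces $2\le M\le N^{1/k}$. So along this sequence $N\to\infty$ and $M=N^{o(1)}$.

From now on all objects depend on the index of a sequence, which we suppress. We ignore finitely many terms when convenient. We write $U\lessapprox V$ if $U\le N^{o(1)}V$, uniformly in the cubes and functions involved.

By the definition of $\eta$, for any $r\lessapprox N$ dyadic cubes $I$ of equal size and functions $h_I$ with spectra in $\theta_I(M^C)$,
$$\Big\|\sum h_I\Big\|_p\lessapprox r^\eta\Big(\sum\|h_I\|_p^2\Big)^{1/2}.\tag{4}$$

Call the members of $\mathcal X$ *leaves*, and let $2^{-T}$ be their side length. Put $F_{\mathcal Y}=\sum_{\omega\in\mathcal Y}f_\omega$ and $F=F_{\mathcal X}$. A sequence of examples is *extremal with parameter $N\to\infty$* if
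$$M\lessapprox1,\qquad|\mathcal X|\lessapprox N,\qquad\|f_\omega\|_p\le1,\qquad\|F\|_p\gtrapprox N^\beta.$$

Extremal sequences exist. In the examples above, discard the $f_\omega$ whose norms are less than $1/N$ times the largest norm. Divide the rest into $O(\log N)$ classes of comparable norm. For one class the decoupling ratio is $\gtrapprox N^\eta$. By (4) this class has $N^{1-o(1)}$ members, and we normalise it.

In an extremal sequence, (4) gives
$$\|F_{\mathcal Y}\|_p\lessapprox|\mathcal Y|^\beta\qquad(\mathcal Y\subset\mathcal X).\tag{5}$$
In particular $|\mathcal X|=N^{1+o(1)}$.

A *refinement* is an extremal sequence with the same parameter, obtained by deleting leaves and passing to a subsequence. If the leaves are split into $N^{o(1)}$ classes, then one class gives a refinement, by the triangle inequality.

For a dyadic cube $I$, let $w(I)$ be the number of leaves in $I$, and let $F_I$ be the sum of the corresponding $f_\omega$. By (3), $F_I$ has spectrum in $\theta_I(M^C)$.

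A *depth* $t$ is a sequence of nonnegative real numbers. Let $\mathcal P_t$ be the set of dyadic cubes of side $2^{-\min(\lceil t\rceil,T)}$ that contain a leaf. We say that $t$ has *level* $\alpha$, a fixed number in $[0,1]$, if
$$|\mathcal P_t|\lessapprox N^\alpha\qquad\text{and}\qquad w(I)\lessapprox N^{1-\alpha}\quad(I\in\mathcal P_t).$$
In that case $|\mathcal P_t|=N^{\alpha+o(1)}$. So levels are unique, nondecreasing in $t$, and preserved by refinement. If $\alpha<1$, then $t<T$.

**Lemma 5 (regularisation).** Given countably many depths, there is a refinement in which each has a level and the following holds. If $t\le t'$ are two of these depths, with levels $\alpha$ and $\alpha'$, then each member of $\mathcal P_t$ contains $\lessapprox N^{\alpha'-\alpha}$ members of $\mathcal P_{t'}$.

*Proof.* Classify the leaves by the values of $\lfloor\log_2w(I)\rfloor$ for their ancestors $I$ at the first $\lfloor\sqrt{\log N}\rfloor$ depths on the list. There are $N^{o(1)}$ classes, so one gives a refinement. Pass to a diagonal subsequence. Then for each listed depth there is $\alpha$ such that every surviving cube of that depth originally contained $N^{1-\alpha+o(1)}$ leaves. Counting the original leaves proves both claims. ∎

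**Lemma 6 (zooming).** If $t$ has level $\alpha<1$, then the leaves in some $I\in\mathcal P_t$ form an extremal sequence with parameter $N^{1-\alpha}$. If $t'\ge t$ has level $\alpha'$ and was regularised together with $t$, its level in the new sequence is $(\alpha'-\alpha)/(1-\alpha)$.

*Proof.* By (4), $N^\beta\lessapprox N^{\alpha\beta}\max_I\|F_I\|_p$. The second claim follows from Lemma 5. ∎

## 4. Synchronising the scales

An arbitrary family need not have any depth whose level is strictly between $0$ and $1$. A geometric progression is an example. Extremal families do have such depths.

**Lemma 7.** Let $0<b<1$ and $a=\eta b/p$. Every extremal sequence has a refinement in which some integer depth has level in $[a,b]$.

*Proof.* We may take $N=|\mathcal X|$. Choose $D\to\infty$ with $D\lessapprox1$ such that $\|F\|_p\ge N^\beta/D$ and $\|F_{\mathcal Y}\|_p\le D|\mathcal Y|^\beta$ for all $\mathcal Y$. Put $R=\lceil D^{2p}\rceil$.

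Call a dyadic cube *heavy* if $w(I)>N^{1-a}$ and *light* if $w(I)<N^{1-b}$. Let $\tau(\omega)\in[1,T]$ be the first integer depth at which the ancestor of $\omega$ is not heavy. By taking quantiles of $\tau$, choose integers
$$0=t_0<t_1<\dots<t_m=T,\qquad m\le R+1,$$
such that for each $k$ at most $N/R$ leaves satisfy $t_{k-1}<\tau(\omega)<t_k$.

Split the leaves with $t_{k-1}<\tau(\omega)\le t_k$ into two sets. Let $\mathcal G_k$ contain those whose ancestor at depth $t_k-1$ is light, and let $\mathcal S_k$ contain the others. We show that the union of the $\mathcal G_k$ is negligible.

Leaves in $\mathcal G_k$ have $\tau<t_k$, so $|\mathcal G_k|\le N/R$. Since $p\beta\ge3$,
$$\sum_k\|F_{\mathcal G_k}\|_p^p\le(R+1)D^p(N/R)^{p\beta}\le2D^{-3p}N^{p\beta}.\tag{6}$$

Now let $k<k'$. Decompose $G=F_{\mathcal G_k}=\sum_IG_I$ and $H=F_{\mathcal G_{k'}}=\sum_JH_J$ over the cubes of depth $t_k$. Every $I$ that occurs is light. Every $J$ that occurs is heavy, so there are at most $N^a$ such $J$.

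As $p-2$ is even, $|H_J|^{p-2}$ has spectrum in $B(0,M^C2^{-t_k})$. Hence $\int G_I\overline{G_{I'}}|H_J|^{p-2}$ vanishes unless $|\gamma(c_I)-\gamma(c_{I'})|\le M^C2^{-t_k}$. By separation, this leaves at most $M^C$ choices of $I'$ for each $I$. Hölder's inequality and (5) give
$$\int|G|^2|H_J|^{p-2}\lessapprox\sum_I\|G_I\|_p^2\,\|H_J\|_p^{p-2}\lessapprox N^{1+2\eta(1-b)}N^{(p-2)\beta}=N^{p\beta-2\eta b}.$$
The triangle inequality in $L^{p-2}(|G|^2dx)$ then gives
$$\int|G|^2|H|^{p-2}\lessapprox N^{a(p-2)}N^{p\beta-2\eta b}\le N^{p\beta-\eta b}.\tag{7}$$

For complex numbers $z_1,\dots,z_m$, considering the two largest shows that
$$\Big|\sum z_k\Big|^p\ll\sum|z_k|^p+m^p\sum_{k<k'}|z_k|^2|z_{k'}|^{p-2}.$$
Since $m\lessapprox1$, (6) and (7) imply $\|\sum_kF_{\mathcal G_k}\|_p=o(\|F\|_p)$. So some $\mathcal S_k$ gives a refinement.

At depth $t_k$, the set $\mathcal S_k$ occupies at most $4N^b$ cubes, because their parents are not light. None of these cubes is heavy. After regularisation, $t_k$ therefore has level in $[a,b]$. ∎

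The next lemma will start the bilinear iteration.

**Lemma 8.** Suppose $t$ has level $\alpha\in(0,1)$. Let $W=N^{1-\alpha}$ and fix $\varepsilon>0$. After passing to a subsequence and deleting some leaves, there are disjoint closed cubes $I_0,J_0\in\mathcal P_t$ with
$$\int|F_{I_0}|^2|F_{J_0}|^{p-2}\gtrapprox W^{p\beta}N^{-\varepsilon}.$$
The remaining family need not be extremal with parameter $N$.

*Proof.* Consider an extremal subfamily with parameter $N^\kappa W$, where $\kappa>0$, that occupies $\lessapprox N^\kappa$ cubes of depth $t$. Initially we have one with $\kappa=\alpha$. In such a subfamily $t$ has level $\alpha^*=\kappa/(\kappa+1-\alpha)$.

Apply Lemma 7 with $b=\alpha^*/2$. This gives a depth $t'<t$ with level between $\eta\alpha^*/(2p)$ and $\alpha^*/2$. Regularise $t'$ and $t$, and zoom at $t'$. We obtain a subfamily of the same kind, with $\kappa$ replaced by a number in $[\kappa/2,(1-\eta/(2p))\kappa]$. After finitely many repetitions, $0<\kappa\le\varepsilon/(p+2)$.

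Let $r=N^\kappa$. At each point choose $I\in\mathcal P_t$ with $|F_I|$ largest. At most nine cubes of $\mathcal P_t$ meet $I$. Therefore
$$|F|^p\lessapprox\sum_I|F_I|^p+r^p\sum_{I\cap J=\emptyset}|F_I|^2|F_J|^{p-2}.$$
The left side has integral $\gtrapprox(rW)^{p\beta}$. The first sum has integral $\lessapprox rW^{p\beta}$, which is smaller by a fixed power of $N$. So one of the $\lessapprox r^2$ pairs has integral $\gtrapprox r^{-p-2}W^{p\beta}$. ∎

## 5. Splitting cannot pause

**Proposition 9.** In an extremal sequence, integer depths $t$ and $nt$ cannot have the same level $\alpha\in(0,1)$.

*Proof.* Suppose they do. Put $\delta=2^{-t}$, $r=N^\alpha$ and $W=N^{1-\alpha}$. Then $nt<T$, and $\delta$ is at most a fixed negative power of $N$.

After regularisation, each $I\in\mathcal P_t$ contains $\lessapprox1$ members of $\mathcal P_{nt}$. After a further refinement, it contains exactly one. The spectrum of $F_I$ then lies in a ball of radius $M^C\delta^n$. Put $S=\sum_{I\in\mathcal P_t}|F_I|^2$.

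*Step 1: bounding $F$ by $S$.* Let $\psi_y(x)=\psi(\delta^n(x-y))$, and let $V$ be the volume of a ball of radius $\delta^{-n}$. By (3), $F_I\psi_y$ has spectrum in $\theta_I(M^C)$. By (4) and then Bernstein's inequality,
$$\|F\psi_y\|_p^2\lessapprox r^{2\eta}\sum_I\|F_I\psi_y\|_p^2\lessapprox r^{2\eta}V^{2/p}\cdot\frac1V\int S\psi_y^2.$$
Raise this to the power $p/2$, integrate in $y$, and use Young's inequality. A factor $V$ cancels, leaving
$$\|F\|_p^2\lessapprox r^{2\eta}\|S\|_{p/2}.\tag{8}$$

*Step 2: bounding $S$.* Let $g_I$ be the sum of $f_\omega\overline{f_{\omega'}}$ over the leaves $\omega,\omega'\subset I$ with $|c_\omega-c_{\omega'}|\ge4M2^{-T}$. Then
$$\big||F_I|^2-g_I\big|\le M^C\sum_{\omega\subset I}|f_\omega|^2.$$
Consequently
$$\Big\|S-\sum_Ig_I\Big\|_{p/2}\lessapprox N,\qquad\|g_I\|_{p/2}\lessapprox W^{2\beta}.\tag{9}$$

Take a pair occurring in $g_I$, and put $h=c_\omega-c_{\omega'}$. By Taylor's theorem, every $\xi\in\theta_\omega(M)-\theta_{\omega'}(M)$ has the form
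$$\xi=h'\gamma'(c_I)+O(M^C\delta|h|),\qquad|h'-h|\le2M2^{-T}\le|h|/2.$$
Decompose $\xi=\xi^\parallel+\xi^\perp$ orthogonally with respect to the line $\mathbb K\gamma'(c_I)$. The spectrum of $g_I$ is thus a compact subset of the cone $\{\xi\ne0:|\xi^\perp|\le\nu|\xi^\parallel|\}$, where $\nu=M^C\delta$.

Fix a smooth function $\chi$ that equals $1$ on $[0,2]$ and vanishes on $[3,\infty)$. Let $\Pi_I$ be the Fourier multiplier with symbol $\chi(|\xi^\perp|/(\nu|\xi^\parallel|))$. Then $\Pi_Ig_I=g_I$.

Up to linear changes of variables, these symbols are one fixed function that is homogeneous of degree zero and smooth away from the origin. By Mikhlin's theorem, the $\Pi_I$ are uniformly bounded on $L^q$ for each $1<q<\infty$. By separation of the tangent lines, the symbols overlap at most $M^C$ times.

It follows that the map $(h_I)\mapsto\sum\Pi_Ih_I$ from $\ell^q(L^q)$ to $L^q$ has norm $\lessapprox1$ for $q=2$, and norm $\lessapprox r^{1-1/p}$ for $q=p$. By Riesz–Thorin, its norm for $q=p/2$ is $\lessapprox r^{1-2/p-1/(p-2)}$. With (9) this gives
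$$\|S\|_{p/2}\lessapprox N+r^{1-1/(p-2)}W^{2\beta}.$$

Substituting in (8) yields
$$\|F\|_p^2\lessapprox N^{2\beta}\big(W^{-2\eta}+r^{-1/(p-2)}\big),$$
which contradicts extremality. ∎

## 6. The bilinear iteration

Put $p_l=l(l+1)$. For $1\le l\le n-1$, put
$$\mu_l=\frac1{n-l+1},\qquad\rho_l=\frac{n-l+1}{l}.$$
Direct calculation gives
$$p_l=\mu_l(p-p_{n-l})+(1-\mu_l)p_{l-1},\qquad\rho_l\rho_{n-l}\ge1,\qquad\rho_{l-1}\ge\rho_l\quad(l\ge2).\tag{10}$$
Here the restriction $l\ge2$ applies only to the last inequality.

We record the iteration by a Markov chain on pairs $(l,\lambda)$. From $(l,\lambda)$ with $l\ge1$, it moves to $(n-l,\rho_l\lambda)$ with probability $\mu_l$, and otherwise to $(l-1,\lambda)$. It stops when $l=0$. Since $1-\mu_l\ge1/2$, it stops almost surely.

Start the chain at $(1,1)$, and let $L$ be the final value of $\lambda$. By (10), every reachable state has $\lambda\ge1$, and also $\rho_l\lambda\ge1$ if $l\ge1$.

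**Lemma 10.** $\mathbb EL=\infty$.

*Proof.* Let $v_l$ be the expected final value of $\lambda$ when the chain starts at $(l,1)$. Then $v_0=1$ and
$$v_l=\frac1l\,v_{n-l}+\frac{n-l}{n-l+1}\,v_{l-1}\qquad(1\le l\le n-1).$$
Every $l$ is reachable from $1$, so if $v_1$ is finite then all the $v_l$ are finite. Summing the equations gives
$$\sum_{l=1}^{n-1}v_l=\sum_{l=1}^{n-1}v_l+\frac{n-1}n,$$
a contradiction. ∎

**Proposition 11.** Let $t$ and $h$ be sequences of positive integers. Suppose that in an extremal sequence the depths $t+jh$, $j\ge0$, have been regularised and have levels $\alpha_j$, with $\alpha_0>0$. Then
$$\eta\,\mathbb E\big[\alpha_{\lfloor L\rfloor}-\alpha_0\big]\le p(\alpha_1-\alpha_0).$$

*Proof.* The claim is trivial if $\alpha_1=1$. So assume $\alpha_1<1$, which gives $t+h<T$. Refine so that all leaves lie in one cube of side at most $M^{-C_0}$, where $C_0$ is large in terms of $n$.

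Fix $\varepsilon>0$, put $W=N^{1-\alpha_0}$, and apply Lemma 8 to obtain $I_0$ and $J_0$. We use only the remaining leaves from now on. The bound (5), and all upper bounds for numbers of leaves and cubes, remain valid. Write
$$\Delta=\operatorname{dist}(I_0,J_0)=2^{-d}.$$
Then $d\le t$ and $\Delta\le2M^{-C_0}$.

Call two dyadic cubes *opposite* if both contain leaves, one lies in $I_0$, and the other lies in $J_0$. For opposite $I,J$ and $0\le l\le n-1$, define
$$B_l(I,J)=w(I)^{-p_l/2}\,w(J)^{-(p-p_l)/2}\,\sup_z\int|F_I(x)|^{p_l}|F_J(x-z)|^{p-p_l}\,dx.$$
Hölder's inequality, with (5) and (10) respectively, gives
$$B_l(I,J)\lessapprox w(I)^{\eta p_l}w(J)^{\eta(p-p_l)}\lessapprox W^{\eta p},\tag{11}$$
$$B_l(I,J)\le B_{n-l}(J,I)^{\mu_l}B_{l-1}(I,J)^{1-\mu_l}\qquad(l\ge1).\tag{12}$$

*Step 1: lower-dimensional decoupling.* Let $1\le l\le n-1$, and let $\delta\in[2^{-T},\delta_I]$ be a power of $2$. We claim that
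$$(\delta_J/\Delta)^{n-l+1}\le(2\delta/\Delta)^l\quad\Longrightarrow\quad B_l(I,J)\lessapprox\max_{I'}B_l(I',J),\tag{13}$$
where $I'$ runs over the dyadic subcubes of $I$ of side $\delta$ that contain leaves.

Use the rescaling (2) with $c=c_J$ and the present $\Delta$. Let $\pi:\mathbb K^n\to\mathbb K^l$ be $A^{-1}$ followed by projection onto the last $l$ coordinates. Put
$$\sigma(u)=\pi\big(\gamma(c_J+\Delta u)-\gamma(c_J)\big).$$
The cube $\tilde I=(I-c_J)/\Delta$ has side at most $1$, and $1\le|u|\le4$ on it. For the curve $(u^j/j!)_{n-l<j\le n}$, the determinant of the first $l$ derivatives is a nonzero constant times $u^{l(n-l)}$. By (2) and the choice of $C_0$, $\sigma$ is therefore an $O(1)$-curve in $\mathbb K^l$ on $\tilde I$. Its derivatives up to order $n$ are $O(1)$.

The spectrum of $F_J$ lies in a translate of $\Theta=\{A_Jv:|v|\le M^C\}$. The matrix $A^{-1}A_J$ is diagonal with entries $(\delta_J/\Delta)^j$. So the hypothesis of (13) gives
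$$\pi\Theta\subset B\big(0,M^C(\delta/\Delta)^l\big).$$
The columns of $\pi A_{I'}$ are $(\delta/\Delta)^j\sigma^{(j)}(c_{\tilde I'})$, where $\tilde I'=(I'-c_J)/\Delta$. Those with $j>l$ are $O((\delta/\Delta)^l)$. Hence
$$\pi\big(\theta_{I'}(M^C)+\Theta-\gamma(c_J)\big)\subset\theta^\sigma_{\tilde I'}(M^{C'}),\tag{14}$$
where $\theta^\sigma$ denotes a box of $\sigma$ and $C'$ depends only on $n$.

Let $\Psi$ be the linear rescaling of $\psi$ adapted to $\Theta$. It has spectrum in $\Theta$, and we normalise it by $\int\Psi^{p_l}=1$. Write $\Psi_y=\Psi(\cdot-y)$.

Restrict the functions $F_{I'}\Psi_y$ to a translate of the range of the adjoint $\pi^*$. This projects their spectra by $\pi$. By (14), after a common modulation we may apply Theorem 2 in dimension $l$. Integrating over the translates and using Minkowski's inequality gives
$$\|F_I\Psi_y\|_{p_l}^2\lessapprox\sum_{I'}\|F_{I'}\Psi_y\|_{p_l}^2.\tag{15}$$
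The loss is $N^{o(1)}$ however small $\delta$ is, because there are $\lessapprox N$ cubes $I'$.

Fix $z$ and put $G=|F_J(\cdot-z)|^{p-p_l}$. The function $F_J$ is reproduced by convolution with a Schwartz kernel adapted to $\Theta$, whose modulus is $O(\Psi^{p_l})$. Jensen's inequality gives $G\ll G*\Psi^{p_l}$. Using (15), and then Minkowski's inequality in $L^{p_l/2}(G\,dy)$, we get
$$\Big(\int|F_I|^{p_l}G\Big)^{2/p_l}\ll\Big(\int\|F_I\Psi_y\|_{p_l}^{p_l}G(y)\,dy\Big)^{2/p_l}\lessapprox\sum_{I'}\Big(\int|F_{I'}|^{p_l}(G*\Psi^{p_l})\Big)^{2/p_l}.$$
Since $G*\Psi^{p_l}$ is an average of translates of $G$, the term for $I'$ is at most
$$w(I')\,w(J)^{(p-p_l)/p_l}B_l(I',J)^{2/p_l}.$$
As $\sum w(I')=w(I)$, this proves (13).

*Step 2: iteration.* For $\lambda\ge1$ put
$$t(\lambda)=d+\lambda(t+h-d)\ge t+\lambda h.$$
If $t(\lambda)\le T$ and $J\in\mathcal P_{t(\lambda)}$, then the hypothesis of (13) holds for the cubes $I'\in\mathcal P_{t(\rho_l\lambda)}$.

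For a reachable state $(l,\lambda)$, let $\Phi_l(\lambda)$ be the maximum of $B_l(I,J)$ over opposite cubes $I\in\mathcal P_{t(\rho_l\lambda)}$ and $J\in\mathcal P_{t(\lambda)}$. When $l=0$ the cube $I$ plays no role.

Let $l\ge1$. If $t(\lambda)$ and $t(\rho_l\lambda)$ are both at most $T$, apply (12). Then apply (13) to each factor with nonzero index. By (10), this only requires subdividing cubes. We obtain
$$\Phi_l(\lambda)\lessapprox\Phi_{n-l}(\rho_l\lambda)^{\mu_l}\,\Phi_{l-1}(\lambda)^{1-\mu_l}.$$
Otherwise one of $I,J$ is a leaf, and (11) gives $\Phi_l(\lambda)\lessapprox W^{\eta(p-2)}$.

Define the numbers
$$g_l(\lambda)=\min\Big\{\eta(1-\alpha_0),\ \liminf\log_N\frac{W^{\eta p}}{\Phi_l(\lambda)}\Big\}.$$
They are nonnegative by (11). The two cases above together imply
$$g_l(\lambda)\ge\mu_l\,g_{n-l}(\rho_l\lambda)+(1-\mu_l)\,g_{l-1}(\lambda)\qquad(l\ge1).$$
A cube $J\in\mathcal P_{t(\lambda)}$ has $w(J)\lessapprox N^{1-\alpha_{\lfloor\lambda\rfloor}}$. So (11) also gives $g_0(\lambda)\ge\eta(\alpha_{\lfloor\lambda\rfloor}-\alpha_0)$.

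Iterate the recursion $k$ times, discard the paths that have not stopped, and let $k\to\infty$. This gives
$$g_1(1)\ge\eta\,\mathbb E\big[\alpha_{\lfloor L\rfloor}-\alpha_0\big].\tag{16}$$

*Step 3: the initial value.* By regularisation, $J_0$ contains $\lessapprox N^{\alpha_1-\alpha_0}$ cubes of $\mathcal P_{t+h}=\mathcal P_{t(1)}$. By Lemma 8 and the triangle inequality, one of them, $J$, satisfies
$$B_1(I_0,J)\gtrapprox W^{\eta p}N^{-\varepsilon-p(\alpha_1-\alpha_0)}.$$
By (13), $B_1(I_0,J)\lessapprox\Phi_1(1)$. Hence $g_1(1)\le p(\alpha_1-\alpha_0)+\varepsilon$.

Combine this with (16). The levels $\alpha_j$ do not depend on $\varepsilon$, so we may let $\varepsilon\to0$. ∎

## 7. Proof of Theorem 2

Apply Lemma 7 with $b=1/2$ to obtain an integer depth $t'$ of level $\alpha'\in(0,1/2]$. Apply it again with $b=\alpha'/2$ to obtain an integer depth $t$ of level $\alpha\in(0,\alpha')$. A dyadic cube has at most four children, so $t'-t\to\infty$.

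Put $t''=t+n(t'-t)$. Regularise $t,t',t''$, and let $\alpha''$ be the level of $t''$. Zoom into a cube of depth $t$ and rescale it to $Q_0$. In the resulting extremal sequence, the depths $t'-t$ and $n(t'-t)$ have levels
$$\frac{\alpha'-\alpha}{1-\alpha}\in(0,1)\qquad\text{and}\qquad\frac{\alpha''-\alpha}{1-\alpha}.$$
Proposition 9 shows that $\alpha''>\alpha'$.

Return to the sequence before zooming. By Lemma 10 there is an integer $k_0$ with
$$\eta\sum_{k=0}^{k_0-1}\mathbb P(L\ge k+1)\ge2p.$$
Fix a positive multiple $H$ of $k_0$ with $2^{-H/k_0}<\alpha''-\alpha'$, and put $h=\lfloor(t'-t)/H\rfloor$.

Regularise the depths $t+jh$, $j\ge0$. Their levels $\alpha_j$ are positive and nondecreasing, with limit $\alpha_\infty\le1$. Put $R_j=\alpha_\infty-\alpha_j$. Proposition 11, applied with $t+jh$ in place of $t$, says that
$$\eta\sum_{k\ge0}\mathbb P(L\ge k+1)(\alpha_{j+k+1}-\alpha_{j+k})\le p(\alpha_{j+1}-\alpha_j).$$
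Summing over $j\ge i$ gives
$$\eta\sum_{k\ge0}\mathbb P(L\ge k+1)R_{i+k}\le pR_i.$$
Since $R_j$ is nonincreasing, it follows that $R_{i+k_0}\le R_i/2$. Therefore
$$R_H\le2^{-H/k_0}<\alpha''-\alpha'.$$

On the other hand, $t+Hh\le t'$ and $t+2nHh\ge t''$. So $\alpha_H\le\alpha'$ and $\alpha_\infty\ge\alpha''$, which gives $R_H\ge\alpha''-\alpha'$. This contradiction shows that $\eta=0$, and completes the induction on $n$. ∎

## 8. Proofs of the counting and growth results

Put $s_0=p/2=n(n+1)/2$ and $E(X)=E_{s_0}(\gamma;X)$. It suffices to prove Theorems 1 and 3 for $s=s_0$. Indeed, for $s<s_0$, appending equal pairs of variables gives $E_s\le|X|^{s-s_0}E_{s_0}$. For $s>s_0$, Young's inequality gives $E_s\le|X|^{2(s-s_0)}E_{s_0}$.

For $x\in X$ put
$$f_x(y)=e^{2\pi i\operatorname{Re}\langle\gamma(x),y\rangle}\,\psi(\rho y)/\|\psi(\rho\,\cdot)\|_p.$$
This function has norm $1$ in $L^p$ and spectrum in $B(\gamma(x),\rho)$. If $\rho$ is small enough in terms of $\gamma$ and $X$, expanding the $p$-th power gives
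$$E(X)=\Big\|\sum_{x\in X}f_x\Big\|_p^p,\tag{17}$$
and likewise for every subset of $X$. In particular, $E^{1/p}$ is subadditive under disjoint unions.

Suppose that $\gamma$ is an $M$-curve on a cube containing $X$. Place the points of $X$ in distinct dyadic subcubes of the same small size, and then take $\rho$ small. By (3), (17) and Theorem 2,
$$E(X)\ll_{n,M,\varepsilon}|X|^{s_0+\varepsilon}.\tag{18}$$

### Proof of Theorem 1

The field generated by $X$ embeds in $\mathbb C$. The system is invariant under translation and dilation, so we may assume $X\subset Q_0$. Apply (18) to $\gamma(z)=(z,\dots,z^n)$. ∎

### Proof of Theorem 3

Constants may now depend on $n$ and $d$. Let $\mathrm{Wr}$ be the Wronskian of $P_1,\dots,P_n$, which is a nonzero polynomial. Let $Z$ consist of $0$ and the zeros of $Q\cdot\mathrm{Wr}$.

We may split $X$ into $O(1)$ parts and discard $X\cap Z$. After a translation, we may therefore assume that $0$ is a nearest point of $Z$ to every $x\in X$, and that $X$ lies in one closed quadrant. A *shell* is a set $\{r\le|z|\le2r\}$.

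*Step 1: the bound holds for the part of $X$ in any shell.* Cover the shell by $O(1)$ squares of side $r/4$. Consider one that contains a point $x\in X$. It lies in the disc $B(x,r/2)$, and the open disc $B(x,r)$ misses $Z$.

Change variable so that $B(x,r)$ becomes the unit disc. Invertible linear changes of $\gamma$ do not affect $E$. So we may assume that the coefficient vectors of the $P_j$ are orthonormal and that the coefficient vector of $Q$ has norm $1$. By compactness, the coefficient vector of $\mathrm{Wr}$ then has norm $\asymp1$.

A polynomial of bounded degree and norm $\asymp1$ with no zero in the unit disc has modulus $\asymp1$ on $|z|\le1/2$, as one sees by factoring it. Since $\det(\gamma',\dots,\gamma^{(n)})=\mathrm{Wr}/Q^n$, a primitive of $(P_1,\dots,P_n)/Q$ on the disc is an $O(1)$-curve on our square. It differs from $\gamma$ by a constant on the intersection of the disc with $U$, which is convex. Now apply (18).

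*Step 2: summing the shells.* Let $\Lambda$ be a large constant. Remove the points whose modulus is within a factor $\Lambda$ of the modulus of a nonzero root of $Q$. These lie in $O(1)$ shells and are covered by Step 1. The other points lie in $O(1)$ annuli, possibly with inner radius $0$ or outer radius $\infty$.

Fix one annulus. Since $n\ge2$, some nonzero linear combination $P$ of the $P_j$ satisfies $\oint P/Q\,dz=0$ around it. Remove shells in the same way for the roots of $P$. We may then assume that $X$ lies in one of the $O(1)$ remaining annuli.

On this annulus, enlarged by a factor $2$ at both ends, factoring gives
$$P(z)/Q(z)=cz^a\big(1+O(1/\Lambda)\big)$$
with $c\ne0$ and an integer $a$ satisfying $|a|\le d$. The vanishing integral forces $a\ne-1$.

Let $\phi$ be the single-valued primitive of $P/Q$ there whose constant Laurent coefficient is zero. The function $\phi-cz^{a+1}/(a+1)$ has mean zero on circles and derivative $O(|c||z|^a/\Lambda)$. Hence $|\phi(z)|\asymp|c||z|^{a+1}$. Each set
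$$X_k=\{x\in X:2^k\le|\phi(x)|<2^{k+1}\}$$
therefore lies in $O(1)$ shells.

As $X$ lies in a quadrant, the segment joining any two of its points stays in the enlarged annulus. It also stays in $U$. So on $X$, a nonzero linear combination of the coordinates of $\gamma$ equals $\phi$ plus a constant. After an affine change, we may assume that $\phi$ is the first coordinate of $\gamma$ on $X$.

Apply the Littlewood–Paley inequality in that coordinate to (17), with $\rho$ small, and then apply Minkowski's inequality. By Step 1,
$$E(X)^{2/p}\ll\sum_kE(X_k)^{2/p}\ll_\varepsilon\sum_k|X_k|^{1+\varepsilon}\le|X|^{1+\varepsilon}.\qquad∎$$

### Proof of Corollary 4

We may assume that $|A|$ is large.

(a) Discard the points $-b_j$ from $A$. Draw parallel lines through these points that avoid the rest of $A$. One of the resulting open strips or half-planes $U$ contains a set $X\subset A$ with $|X|\gg_n|A|$.

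On $U$ choose branches $\gamma_j(z)=\log(z+b_j)$. Their derivatives are linearly independent. By Cauchy–Schwarz and Theorem 3, the $m$-fold sumset of $\gamma(X)$ has size at least
$$|X|^{2m}/E_m(\gamma;X)\gg|A|^{\min\{m,\,n(n+1)/2\}-\varepsilon}.$$
Each $\operatorname{Im}\gamma_j$ ranges over an interval of length at most $\pi$. So coordinatewise exponentiation is $O_{m,n}(1)$-to-one on this sumset. Its image lies in the Cartesian product of the sets $(A+b_j)^{(m)}$.

(b) Apply (a) with $n=2k$ and distinct $b_j\in-A$, or distinct $b_j\in A$. Here $m\le n(n+1)/2$ and $m/n>k$.

(c) Put $n=2k+1$, so that $m=n(n+1)/2$. The claim is trivial if $|A|<4nK$, so assume otherwise.

Let $r(x)=|\{b\in A:x-b\in A\}|$. The points with $r(x)\ge|A|/(2K)$ contribute at least $|A|^2/2$ to $\sum_xr(x)$. Therefore
$$\sum_xr(x)(r(x)-1)\cdots(r(x)-n+1)\gg_n|A|^2(|A|/K)^{n-1}.$$
By averaging, there are distinct $b_1,\dots,b_n\in A$ such that $X=\bigcap_j(A+b_j)$ has size $\gg_n|A|K^{-2k}$. Since $X-b_j\subset A$ for every $j$, part (a) gives $|A^{(m)}|\gg|X|^{k+1-\varepsilon}$, as required. ∎
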